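# A Constant-Factor Approximation for Stochastic Orienteering

Claude

*Autonomous unpublished manuscript*

## Abstract

In *stochastic orienteering*, jobs with known rewards and independent random sizes are located in a metric space. A policy travels from job to job, and learns the size of a job only by processing it. Travel and processing share one time budget $B$, and the goal is to maximize the expected reward of the jobs finished in time. The best guarantee we know of for this problem is $\Omega(1/\log\log B)$, due to Gupta et al. [GKNR15]. Bansal and Nagarajan [BN15] showed that non-adaptive policies cannot achieve a constant factor. We prove that:

- an adaptive policy earning a constant fraction of the optimum can be computed in polynomial time, and
- the adaptivity gap is $\Theta(\log\log B/\log\log\log B)$, which improves both the upper bound $O(\log\log B)$ and the lower bound $\Omega(\sqrt{\log\log B})$.

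Our analyses resemble the sample-path charging argument that Gupta and Nagarajan [GN13] used for stochastic probing.

## 1 Introduction

We consider a routing problem with uncertain processing times, introduced in [GKNR15]. An instance consists of an $n$-point metric $(V,d)$ with non-negative integer distances, a root $\rho\in V$, and an integer budget $B$. Each $v\in V$ holds a job with a *reward* $r_v\ge0$ and a random *size* $S_v\in\mathbb Z_{\ge0}$. The sizes are independent, and their distributions are given as explicit lists.

A policy starts at $\rho$ at time zero. At each step it picks a job $v$ that it has not yet attempted, travels there, and waits $S_v$ time units for the job to finish. Jobs cannot be cancelled. If $v$ finishes by time $B$, it is *completed* and pays $r_v$. Otherwise it *fails*. We write $\mathsf{opt}$ for the largest expected reward of any policy.

Like the stochastic probing problem of [GN13], this problem has a deterministic "outer" constraint (travel) and a random "inner" one (waiting). The difficulty is that the two draw on the same budget. A good policy may revise its split of that budget many times as sizes are revealed.

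Gupta et al. [GKNR15] fix the split in advance, and obtain a non-adaptive policy of value $\Omega(\mathsf{opt}/\log\log B)$. Bansal and Nagarajan [BN15] gave instances on which every non-adaptive policy loses a factor of $\Omega(\sqrt{\log\log B})$. This left two questions. Can an efficient adaptive algorithm achieve a constant factor? And how much exactly do non-adaptive policies lose?

### 1.1 Our Results

Our main result answers the first question.

**Theorem 1.1 (Adaptive Orienteering).** *There is a polynomial-time algorithm that, for any stochastic orienteering instance, computes an adaptive policy with expected reward $\Omega(\mathsf{opt})$.*

The running time is polynomial in the input length, so it depends on $B$ only through $\log B$. We have not optimized the constant. The policy moves away from the root in *batches*. Each batch is a fixed list of jobs, all farther from the root than every job attempted before. A deterministic orienteering algorithm generates the batches, and a dynamic program chooses among them adaptively.

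The analysis resembles that of [GN13, Section 2]. There, a separate certificate is built for each sample path, and it charges every probed element its *probability* rather than its outcome. An outcome is independent of the decision to probe, so on averaging over paths these charges become realized quantities, which are easy to bound.

We work with the sample paths of the optimal policy. Each attempted job is charged the expected drop it causes in a potential derived from our dynamic program. Since each path gets its own certificate, we may cut the path into batches with hindsight. After averaging, the charges become actual drops in the potential, and these telescope.

A simpler charging argument gives the upper bound in our answer to the second question.

**Theorem 1.2 (Adaptivity Gap).** *The worst adaptivity gap over instances with budget at most $B$ is $\Theta\big(\frac{\log\log B}{\log\log\log B}\big)$. Over instances with at most $n$ jobs it is $\Theta\big(\frac{\log n}{\log\log n}\big)$. The lower bounds hold on a line, with unit rewards and two-point size distributions.*

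### 1.2 Applications

**Fixed Routes.** Sometimes the route must be announced in advance. The algorithm of [GKNR15] approximates the best non-adaptive policy within a constant factor. By Theorem 1.2 it therefore earns an $\Omega(\log\log\log B/\log\log B)$ fraction of $\mathsf{opt}$, and no non-adaptive algorithm has an asymptotically better guarantee.

**Correlated Rewards.** If the reward of a job may be correlated with its size, the adaptivity gap is still $O(\log\log B)$ [BN15]. Our lower bound applies to this more general problem, so that bound is tight up to a factor of $O(\log\log\log B)$.

### 1.3 Other Related Work

Dean et al. [DGV08] studied stochastic knapsack, which is the case where all distances are zero. We use their truncated mean sizes. Guha and Munagala [GM09] gave constant-factor algorithms for bandit problems with *separate* budgets for moving and playing. Gupta et al. [GNS16] bounded adaptivity gaps for probing under general outer constraints, including a fixed travel budget. For correlated rewards, see [GKNR15, BN15, AS24].

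Blum et al. [BCK+07] gave the first constant-factor algorithm for deterministic orienteering, and it was improved in [BBCM04, CKP12]. We borrow two ideas from that line of work. One is to measure a path by its excess over the distance from the root (called *regret* in [FS14]). The other is to join subpaths from disjoint distance ranges by dynamic programming.

Our proof of Theorem 1.2 refines both earlier bounds. The upper bound in [GKNR15] also takes a union bound over size scales, and we gain by arranging to use a Poisson-type upper tail. Our lower bound is a pruned and simplified version of the binary tree of [BN15].

### 1.4 Preliminaries

**Policies.** A *non-adaptive* policy is a fixed list of jobs, and $\mathsf{na}$ is the best value of such a list. The *adaptivity gap* is $\mathsf{opt}/\mathsf{na}$. We fix a deterministic optimal policy that stops at its first failure. A *run* is a sample path of this policy.

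**Delays.** The *height* of $v$ is $h(v)=d(\rho,v)$. We delete all vertices of height more than $B$, and set $b_v=B+1-h(v)\ge1$. A policy located at $v$ at time $T$ has *delay* $T-h(v)$. Thus job $v$ is completed exactly when it finishes with delay less than $b_v$.

Processing $v$ increases the delay by $S_v$. Moving from $u$ to $v$ increases it by the *cost*
$$c(u,v)=d(u,v)+h(u)-h(v).$$
Costs obey the triangle inequality, and
$$\max\{0,\;2(h(u)-h(v))\}\le c(u,v)\le 2d(u,v).\tag{1}$$
The length of a $u$–$v$ path equals its total cost plus $h(v)-h(u)$.

**Truncated Sizes.** For $\theta>0$, let $\mu_v(\theta)=\mathbb E\min\{S_v/\theta,1\}$. This is non-increasing in $\theta$, and $\mu_v(\theta)\le\gamma\,\mu_v(\gamma\theta)$ for $\gamma\ge1$. For any fixed set $J$ of jobs,
$$\Pr\Big[\sum_{v\in J}S_v\ge\theta\Big]\le\mathbb E\min\Big\{\sum_{v\in J}S_v/\theta,\,1\Big\}\le\sum_{v\in J}\mu_v(\theta).\tag{2}$$

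**Charging Expectations.** We need the following form of the identity from [GN13].

**Lemma 1.3.** *Let $v_1,v_2,\dots$ be the jobs attempted in a run. For each $i$, let $\varphi_i$ be a non-negative function determined by the history before $S_{v_i}$ is revealed. Let $\bar\varphi_i$ be its mean under the size distribution of $v_i$. Then $\mathbb E\sum_i\varphi_i(S_{v_i})=\mathbb E\sum_i\bar\varphi_i$.*

**Proof:** Condition on the history before step $i$. It determines whether the step occurs, and if so it determines $v_i$ and $\varphi_i$. The size of that job is independent of this history. Now sum over $i$. ∎

Let $r^*=\max_v r_v\Pr[S_v<b_v]$ be the best value of a one-job policy. Then $r^*\le\mathsf{na}\le\mathsf{opt}\le nr^*$, so we may assume $r^*>0$. Call $v$ *risky* if $\Pr[S_v\ge b_v]>1/2$, and *safe* otherwise. Every safe job has $r_v\le2r^*$.

**Claim 1.4.** *Risky jobs contribute at most $2r^*$ to $\mathsf{opt}$.*

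**Proof:** A run attempts at most one job with $S_v\ge b_v$. By Lemma 1.3, it attempts at most two risky jobs in expectation. Each attempt has conditional expected reward at most $r^*$. ∎

**Deterministic Orienteering.** This is the only external result used in our proofs.

**Theorem 1.5 ([BBCM04, CKP12]).** *Given a metric, non-negative vertex weights, vertices $u,v$ and a bound $D\ge d(u,v)$, one can find in polynomial time a $u$–$v$ path of length at most $D$ whose weight is at least $1/3$ of the maximum over all such paths.*

### 1.5 Outline

Section 2 treats non-adaptive policies and proves Theorem 1.2. Section 3, which does not depend on Section 2, proves Theorem 1.1. A routine discretization is deferred to Appendix A.

## 2 Non-Adaptive Stochastic Orienteering

### 2.1 Bounding the Adaptivity Gap

In this subsection we account only for safe jobs. Set $q_v=r_v/(8\,\mathsf{na})$, so that $q_v\le1/4$. The *scales* are $1,2,4,\dots,2^k$, where $k=\lceil\log_2(B+1)\rceil$. Let $\theta_v$ be the largest scale $\theta$ with $\mu_v(\theta)>q_v$, or zero if there is none.

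For a given run, let $Z$ be the total size of all completed jobs. Call a completed safe job *cheap* if $2\theta_v\le Z+1$.

**Lemma 2.1.** *In every run, the cheap jobs have total reward at most $2\,\mathsf{na}$.*

**Proof:** Fix the run, and hence $Z$. If $v$ is cheap, then $\max\{1,2\theta_v\}$ is a scale that exceeds $\theta_v$ and is at most $Z+1$. Hence $\mu_v(Z+1)\le q_v$.

Suppose the lemma fails. Each safe reward is at most $2\,\mathsf{na}$, so some set $J$ of cheap jobs has total reward in $(2\,\mathsf{na},4\,\mathsf{na}]$. Consider the non-adaptive policy that visits $J$ in the order of the run. It travels at most $B-Z$. By (2), its sizes sum to more than $Z$ with probability at most $\sum_{v\in J}q_v\le1/2$. So its value exceeds $\mathsf{na}$, a contradiction. ∎

Let $\mathcal T$ consist of zero and all the values $\theta_v$. Put $N=\max\{16,|\mathcal T|\}$, and note that $|\mathcal T|\le\min\{n+1,k+2\}$. The next lemma gives both upper bounds in Theorem 1.2.

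**Lemma 2.2.** $\mathsf{opt}\le\big(26+12\frac{\ln N}{\ln\ln N}\big)\,\mathsf{na}$.

**Proof:** Define
$$W_v=\frac{q_v}{\mu_v(\theta_v)}\min\{S_v/\theta_v,1\}\ \text{ if }\theta_v>0,\qquad W_v=q_v\ \text{ otherwise.}$$
Then $W_v\in[0,1]$ and $\mathbb EW_v=q_v$. Let $A$ be the set of safe jobs attempted, and let $A_\tau=\{v\in A:\theta_v\le\tau\}$. With $t=\ln\ln N$, set
$$D_\tau=\sum_{v\in A_\tau}\big(tW_v-(e^t-1)q_v\big).$$
By convexity, $\mathbb Ee^{tW_v}\le1+(e^t-1)q_v\le\exp((e^t-1)q_v)$. Conditioning on one attempt at a time gives $\mathbb Ee^{D_\tau}\le1$ for each fixed $\tau$. Jensen's inequality then gives $\mathbb E\max_{\tau\in\mathcal T}D_\tau\le\ln N$.

Now fix a run, and take the largest $\tau\in\mathcal T$ with $2\tau\le Z+1$.

- The set $A_\tau$ consists of the cheap jobs and possibly the failed job. Lemma 2.1 gives $\sum_{A_\tau}q_v\le1/2$. Hence $\sum_{A_\tau}W_v\le(D_\tau+\frac12\ln N)/t$.
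- Each completed job in $A\setminus A_\tau$ has $W_v\le S_v/\theta_v\le2S_v/(Z+1)$. Allowing for the failed job, $\sum_{A\setminus A_\tau}W_v\le3$.

Averaging over runs and using Lemma 1.3,
$$\mathbb E\sum_{v\in A}q_v=\mathbb E\sum_{v\in A}W_v\le3+\frac{3\ln N}{2\ln\ln N}.$$
Multiply by $8\,\mathsf{na}$, and add the risky jobs using Claim 1.4. ∎

### 2.2 A Tight Example

Fix an integer $K\ge2$. The jobs are the binary strings of length less than $K^2$ that contain at most $2K$ ones. Their number is $n\le K^2(K^2+1)^{2K}=K^{O(K)}$. They form a binary tree, in which $v0$ is the left child of $v$ and $v1$ is the right child.

Let $\alpha(v)\in\{1,\dots,n\}$ be the position of $v$ in the in-order traversal. Let $\beta(v)$ be one more than the largest position in the subtree of $v$. Set $B=2^{n+1}-1$. Place $\rho$ at the origin of a line and job $v$ at the point $2^{n+1}-2^{\beta(v)}$, so that $b_v=2^{\beta(v)}$. Every reward is one. The size of $v$ is $2^{\alpha(v)}$ with probability $1/K$, and zero otherwise.

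**Claim 2.3.** $\mathsf{opt}\ge K^2/2$.

**Proof:** Start with the empty string. After job $v$, go to $v0$ if $S_v=0$ and to $v1$ otherwise, stopping if that child does not exist. The value of $\beta$ never increases, so all moves are away from $\rho$ and have cost zero.

When $v$ finishes, the delay is a sum of distinct powers $2^{\alpha(u)}$, where $u=v$ or $v$ lies in the right subtree of $u$. All these $u$ have $\alpha(u)\le\alpha(v)$. So the delay is below $2^{\alpha(v)+1}\le b_v$, and no job fails.

By Markov's inequality, $K^2-1$ trials produce at most $2K$ ones with probability at least $1/2$. In that case the policy completes $K^2$ jobs. ∎

**Claim 2.4.** $\mathsf{na}\le3K$.

**Proof:** Let $v$ be the $i$-th job of a list, and let $u$ be an earlier job.

- Case I: $\beta(u)<\beta(v)$. Then $c(u,v)=2(b_v-b_u)\ge b_v$, so $v$ always fails.
- Case II: $\alpha(u)\ge\beta(v)$. Then $v$ fails whenever $S_u>0$.
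- Case III: $\alpha(u)<\beta(v)\le\beta(u)$. Let $z$ be the node in position $\beta(v)-1$. Then either $z=u$, or $z$ lies in the right subtree of $u$. Since $z$ has at most $2K$ ones, at most $2K+1$ nodes satisfy this condition, and $v$ is one of them.

Hence $v$ is completed with probability at most $(1-1/K)^{\max\{0,\,i-1-2K\}}$. These bounds sum to at most $3K$. ∎

The gap is thus at least $K/6$, while $n$ and $\log B$ are both $K^{O(K)}$. This completes the proof of Theorem 1.2.

## 3 Adaptive Stochastic Orienteering

We now prove Theorem 1.1. The algorithm tries each guess $G\in\{r^*,2r^*,4r^*,\dots\}$ up to $nr^*$. Each guess yields a policy and a valid lower bound on its value, and we keep the policy with the largest bound. One guess lies in $(\mathsf{opt}/2,\mathsf{opt}]$. So it suffices to obtain a bound of $\Omega(G)$ whenever $G\le\mathsf{opt}$.

Fix such a guess, and set
$$\varepsilon=1/3072,\qquad\delta=G/(600n^2).$$

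### 3.1 Removing the Easy Cases

Call job $v$ *good* if
$$\tfrac{G}{12}\,\mu_v(b_v)\le r_v\le\varepsilon G.$$
A path starting at $v$ is *short* if its length is at most $\frac{31}{32}b_v$.

**Lemma 3.1.** *Given a short path whose good jobs have total reward at least $\varepsilon G$, we can find a non-adaptive policy of value at least $\varepsilon G/2$.*

**Proof:** Let the path start at $v$. List its good jobs in order, and let $J$ be the shortest prefix with reward at least $\varepsilon G$. The reward of $J$ is at most $2\varepsilon G$. Each $u\in J$ has $b_u\le b_v+d(u,v)\le2b_v$, and so
$$\mu_u(b_v/32)\le64\,\mu_u(b_u)\le768\,r_u/G.$$
These bounds sum to at most $1536\,\varepsilon=1/2$. By (2), the sizes in $J$ sum to less than $b_v/32$ with probability at least $1/2$. In that case the list $J$ finishes before time $h(v)+b_v=B+1$. ∎

If $r^*\ge\varepsilon G/2$, we output the best single job. Otherwise we apply Theorem 1.5 to every pair of endpoints, looking for a short path with large good reward. If we find reward at least $\varepsilon G$, we use Lemma 3.1. From now on we may therefore assume that
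$$r^*<\varepsilon G/2,\quad\text{and every short path has good reward less than }3\varepsilon G.\tag{3}$$

In a run, call a completed job $v$ *late* if it finishes with delay at least $b_v/32$. The completed jobs before the first late one are *early*. If no job is late, all completed jobs are early. Let $R$ be the total reward of the good early jobs.

**Lemma 3.2.** $\mathbb E R\ge0.74\,G$.

**Proof:** Let $z$ be the last completed job of a run, and let $v$ be any completed job. Then $d(v,z)\le B-h(v)$, so $b_z\le2b_v$. The completed sizes sum to less than $b_z$, and hence $\sum S_v/b_v\le2$ over the completed jobs. Allowing for the failed job and applying Lemma 1.3,
$$\mathbb E\sum_{v\text{ attempted}}\mu_v(b_v)\le3.$$
So jobs with $r_v<\frac G{12}\mu_v(b_v)$ contribute at most $G/4$ to $\mathsf{opt}$.

Jobs with $r_v>\varepsilon G>2r^*$ are risky, and contribute at most $\varepsilon G$ by Claim 1.4. Finally, the completed jobs from the first late one onwards lie on a short path. By (3), their good reward is less than $3\varepsilon G$. What remains is at least $(3/4-4\varepsilon)G\ge0.74\,G$. ∎

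### 3.2 Batch Policies

If job $u$ finishes with delay $X$, its *soft reward* is $r_u(1-X/b_u)^+$. This never exceeds the true reward, and it is convex in $X$.

A *batch* is a non-empty list of distinct good jobs, and a *menu* is a set of batches. A *state* $(v,Y,F)$ consists of a vertex $v$, a real delay $Y\ge0$ and a real *frontier* $F$. A batch is *admissible* if all its jobs have height greater than $F$.

A *batch policy* repeatedly either stops, or picks an admissible batch from the menu and processes all of it in order. The frontier then becomes the largest height in that batch. In particular, no job is attempted twice.

Let $U(v,Y,F)$ be the best expected soft reward of a batch policy from the given state. Explicitly, it is the maximum of zero and the quantities
$$\mathbb E\Big[\sum_{j=1}^k r_{u_j}\Big(1-\frac{Y+\Delta_j}{b_{u_j}}\Big)^{+}+U\big(u_k,\;Y+\Delta_k,\;\max_jh(u_j)\big)\Big]\tag{4}$$
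over admissible batches $(u_1,\dots,u_k)$. Here $u_0=v$ and $\Delta_j=\sum_{i=1}^j(c(u_{i-1},u_i)+S_{u_i})$. We write $U_0=U(\rho,0,-1)$.

**Claim 3.3.** *For every menu:*

1. *$U(v,Y,F)$ is convex and non-increasing in $Y$.*
2. *$U(v,Y,F)\ge U(z,Y',F')$ whenever $Y'\ge Y+c(v,z)$ and $F'\ge F$.*

**Proof:** The first part follows from (4) by induction on the number of jobs above the frontier, since the $\Delta_j$ do not depend on $Y$.

For the second part, a batch admissible at $F'$ is also admissible at $F$. The delay on reaching its first job satisfies $Y+c(v,u_1)\le Y'+c(z,u_1)$, and (4) is non-increasing in this delay. ∎

The next lemma is proved in Appendix A.

**Lemma 3.4.** *Given a menu, we can evaluate at any state with integer delay a function $\widehat U$ satisfying $U-\delta\le\widehat U\le U$. We can also compute a policy with expected reward at least $\widehat U(\rho,0,-1)$. The time is polynomial in the sizes of the instance and the menu.*

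### 3.3 How to Build the Menu

**The Algorithm.** Let $H=\{-1\}\cup\{h(v):v\in V\}$. Let $\Gamma$ consist of zero and the powers of two in $[1,2B]$. We price each job by the expected damage that its size does to the value of later batches. Finding a batch is then a deterministic orienteering problem.

> **Algorithm 3.1: Building the Menu**
>
> Start with an empty menu. Consider $F'\in H$ in decreasing order. For every $F\in H$ with $F<F'$, every $v,z\in V$, and every $y,L\in\Gamma$ with $L\ge c(v,z)$:
>
> 1. The *candidates* are the good jobs $u$ with $F<h(u)\le F'$ and $d(u,z)\le y$.
> 2. For each candidate $u$, define its price and weight by
> $$\pi_u=U(z,3y,F')-\mathbb E\,U(z,3y+S_u,F'),\qquad w_u=r_u/2-\pi_u.$$
> Use Lemma 3.4 to compute $\widehat w_u$ with $|\widehat w_u-w_u|\le\delta$.
> 3. Give each candidate weight $\widehat w_u^{\,+}$ and every other vertex weight zero. Use Theorem 1.5 to find a $v$–$z$ path of cost at most $L$, that is, of length at most $L+h(z)-h(v)$.
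> 4. Let $J$ list the candidates on this path with $\widehat w_u>0$, in order. If $J$ is non-empty, add it to the menu.

A batch added in round $F'$ or later contains only jobs of height at most $F'$. Such a batch does not affect $U(\cdot,\cdot,F')$. So the prices are the same whether $U$ refers to the current menu or the final one. From now on, $U$ refers to the final menu.

The algorithm makes $O(n^4|\Gamma|^2)$ orienteering calls and runs in polynomial time. We output the policy given by Lemma 3.4 for the final menu.

### 3.4 Bounding the Optimal Policy

**The Charges.** For $v\in V$ and $\theta,X\ge0$, define
$$g_v(\theta)=U\big(v,\;2\theta,\;h(v)+\theta\big),\qquad\Phi(v,X)=\int_0^1 g_v\Big(\frac X{2\xi}\Big)\,d\xi .$$
Both functions are non-negative, and both are non-increasing by Claim 3.3. Suppose the optimal policy arrives at its $i$-th job $v_i$ with delay $X$. We charge this job
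$$\ell_i=\mathbb E_S\big[\Phi(v_i,X)-\Phi(v_i,X+S)\big]\ge0,$$
where $S$ is a fresh sample from the size distribution of $v_i$.

**Lemma 3.5.** $\mathbb E\sum_i\ell_i\le U_0$.

**Proof:** Track $\Phi$ along a run. It starts at $U(\rho,0,0)\le U_0$.

Consider a move from $u$ to $v$, which changes the delay from $X$ to $X'=X+c(u,v)$. For each $\xi\in(0,1]$ we have $X'/\xi\ge X/\xi+c(u,v)$. By (1), we also have $h(v)+X'/(2\xi)\ge h(u)+X/(2\xi)$. Claim 3.3 therefore shows that moves never increase $\Phi$.

So in every run, the drops in $\Phi$ caused by processing sum to at most $U_0$. By Lemma 1.3, their expected sum is $\mathbb E\sum_i\ell_i$. ∎

The main lemma says that these charges pay for the reward on every sample path.

**Lemma 3.6.** *In every run, $R\le18\,U_0+12\sum_i\ell_i+G/50$.*

Before proving it, we observe that it implies Theorem 1.1. Taking expectations and using Lemmas 3.2 and 3.5,
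$$0.74\,G\le30\,U_0+0.02\,G.$$
Hence $U_0\ge0.024\,G$, and our policy earns at least $\widehat U(\rho,0,-1)\ge U_0-\delta\ge G/50$. Together with the easy cases, the algorithm earns at least $\varepsilon G/2$ in every case.

**Cutting a Run into Blocks.** Fix a run for the rest of this section. Let $v_1,\dots,v_m$ be its early jobs. Write $h_i=h(v_i)$, let $T_i$ be the finishing time of $v_i$, and let $X_i=T_i-h_i$. Both $T_i$ and $X_i$ are non-decreasing in $i$.

**Claim 3.7.** *We can partition $\{1,\dots,m\}$ into intervals, called blocks, and give each block $I$ one of three colors and an anchor $a(I)\in[\max I,\,m]$, so that:*

1. *$h_{a(I)}\le T_i\le T_{a(I)}$ for all $i\in I$.*
2. *If $I'$ is an earlier block with the same color as $I$, then $T_{a(I')}<h_i$ for all $i\in I$. In particular, $a(I')<\min I$.*

**Proof:** We work backwards from $e_1=m$. Given $e_k\ge1$, let $a_k$ minimize $h_j$ over $j\in[e_k,m]$. Let $e_{k+1}$ be the number of indices $i$ with $T_i<h_{a_k}$. Since $h_{a_k}\le h_{e_k}\le T_{e_k}$, we have $e_{k+1}<e_k$.

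The $k$-th block is $I_k=\{e_{k+1}+1,\dots,e_k\}$, with anchor $a_k$ and color $k\bmod3$. We stop when $e_{k+1}=0$. The first property holds by construction.

Whenever $e_{k+1}\ge1$, the construction also gives
$$T_{e_{k+1}}<h_j\quad\text{for all }j\ge e_k.\tag{5}$$
Since $h_{a_{k+1}}\le T_{e_{k+1}}$, it follows that $a_{k+1}<e_k$. Now let $k'\ge k+3$ and $i\in I_k$. Then $a_{k'}<e_{k+2}$ and $i>e_{k+1}$. Applying (5) with $k+1$ in place of $k$ gives $T_{a_{k'}}\le T_{e_{k+2}}<h_i$. ∎

Next we show that the damage a job would do at the anchor is bounded by a constant times the charge it received when it was attempted.

**Lemma 3.8.** *Let $i$ lie in a block with anchor $a$. Put $z=v_a$, $x=X_a$ and $f(Y)=U(z,Y,T_a)$. Then $d(v_i,z)\le x$. Moreover, if $S$ is a fresh sample of the size of $v_i$, then*
$$\mathbb E_S\big[f(3x)-f(3x+S)\big]\le6\,\ell_i.$$

**Proof:** By Claim 3.7, $d(v_i,z)\le T_a-T_i\le T_a-h_a=x$.

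Let $X\le x$ be the delay on arrival at $v_i$. Write $g=g_{v_i}$ and $\theta_0=(x+X)/2$, so that $X\le\theta_0\le x$. We first compare $f$ with $g$ in both directions.

The run passes from $v_i$ to $z$, so $c(v_i,z)\le x-X$. This gives $2\theta_0+c(v_i,z)\le2x$. By (1) it also gives $h_i-h_a\le(x-X)/2$, which is the same as $h_i+\theta_0\le T_a$. By Claim 3.3,
$$f(2x)\le g(\theta_0).\tag{6}$$
In the other direction, $c(z,v_i)\le2x$ by (1), and $T_a=h_a+x\le h_i+2x$. By Claim 3.3 again,
$$f(Y)\ge g(Y/2+x)\quad\text{for all }Y\ge2x.\tag{7}$$

Fix a size $s>0$ and put $M=\max\{s,x\}$. If $s\le x$, convexity gives
$$f(3x)-f(3x+s)\le\tfrac sx\big(f(2x)-f(3x)\big).$$
If $s>x$, monotonicity gives $f(3x)-f(3x+s)\le f(2x)-f(3x+s)$. In both cases (6) and (7) imply
$$f(3x)-f(3x+s)\le\frac sM\big(g(\theta_0)-g(3M)\big).\tag{8}$$

We now bound the drop in $\Phi$ from below. Take any level $\lambda$ with $g(3M)\le\lambda<g(\theta_0)$. We claim that the set of $\xi\in(0,1)$ satisfying
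$$g\Big(\frac{X+s}{2\xi}\Big)\le\lambda<g\Big(\frac X{2\xi}\Big)\tag{9}$$
has measure at least $s/(6M)$. Let $\theta=\sup\{t\ge0:g(t)>\lambda\}$, which lies in $[\theta_0,3M]$.

- If $\theta=0$, then $X=0$ and (9) holds for every $\xi$.
- If $\theta>0$, then (9) holds whenever $X/(2\theta)<\xi<(X+s)/(2\theta)$. Since $X\le\theta$, this interval starts at or below $1/2$. Its intersection with $(0,1)$ therefore has length at least $\min\{1/2,\,s/(2\theta)\}\ge s/(6M)$.

Integrating over $\lambda$ gives
$$\Phi(v_i,X)-\Phi(v_i,X+s)\ge\frac s{6M}\big(g(\theta_0)-g(3M)\big).$$
Together with (8), this shows that
$$f(3x)-f(3x+s)\le6\big(\Phi(v_i,X)-\Phi(v_i,X+s)\big).$$
This inequality also holds for $s=0$. Taking the expectation over $s$ proves the lemma. ∎

**From Blocks to Batches.** With a block $I$ having anchor $a$, we associate the state $\sigma(I)=(v_a,6X_a,T_a)$. Let $\sigma^-(I)$ be the state of the preceding block of the same color, or $(\rho,0,-1)$ if there is none.

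**Lemma 3.9.** *For every block $I$,*
$$U(\sigma^-(I))-U(\sigma(I))\;\ge\;\frac13\sum_{i\in I:\ v_i\text{ good}}\Big(\frac{r_{v_i}}2-6\,\ell_i\Big)-2n\delta.$$

**Proof:** Write $\sigma^-(I)=(v,6x^-,T^-)$ and $\sigma(I)=(z,6x,T)$, and let $f(Y)=U(z,Y,T)$. Let $F$ and $F'$ be the largest elements of $H$ that are at most $T^-$ and $T$, respectively. Note that $f(Y)=U(z,Y,F')$. Choose $y,L\in\Gamma$ with
$$x\le y\le2x,\qquad x-x^-\le L\le2(x-x^-).$$

By Claim 3.7, every $i\in I$ has $F<h_i\le F'$. The run also contains a $v$–$z$ path through the jobs of $I$ with cost at most $x-x^-$. So Algorithm 3.1 makes a call with these parameters. Let $J$ be the list it produces.

*The weight of $J$.* By Lemma 3.8, each good job $v_i$ with $i\in I$ is a candidate. Since $f$ is convex, $f(Y)-f(Y+s)$ is non-increasing in $Y$. As $3y\ge3x$, Lemma 3.8 gives $\pi_{v_i}\le6\ell_i$. Theorem 1.5 and the bound $|\widehat w_u-w_u|\le\delta$ now give
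$$\sum_{u\in J}w_u\ge\frac13\sum_{i\in I:\ v_i\text{ good}}\Big(\frac{r_{v_i}}2-6\,\ell_i\Big)-2n\delta.$$

It remains to show that
$$U(v,6x^-,T^-)\ge f(6x)+\sum_{u\in J}w_u.\tag{10}$$
If $J$ is empty, this follows from Claim 3.3. Otherwise $J$ is admissible at frontier $T^-$, and we evaluate (4) for it. Let $Z$ be the sum of fresh sizes of the jobs in $J$. Throughout the batch, and even after a further move to $z$, the delay is at most $6x^-+L+Z\le6x+Z$.

*The reward during the batch.* Since $z$ is early, $x<b_z/32$. Each $u\in J$ is within distance $2x$ of $z$. Hence $\frac{15}{16}b_z\le b_u\le\frac{17}{16}b_z$, and so $6x\le b_u/5$.

The path through $J$ from its first job to its last has length at most $L+2y\le6x$, so it is short. By (3), the reward of $J$ is less than $3\varepsilon G$. For $u\in J$, inequality (2) and the definition of good jobs give
$$\mathbb E\min\{Z/b_u,1\}\le\sum_{u'\in J}2\mu_{u'}(b_{u'})\le\frac{24}G\sum_{u'\in J}r_{u'}\le72\,\varepsilon.$$
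So the expected soft reward of $u$ is at least $r_u(4/5-72\varepsilon)\ge r_u/2$.

*The value after the batch.* All jobs of $J$ have height at most $T$. By Claim 3.3, the value after the batch is at least $f(6x+Z)$. The function $s\mapsto f(6x)-f(6x+s)$ is concave and vanishes at zero, so it is subadditive. Using this and $6x\ge3y$,
$$f(6x)-\mathbb Ef(6x+Z)\le\sum_{u\in J}\mathbb E\big[f(6x)-f(6x+S_u)\big]\le\sum_{u\in J}\pi_u.$$
Adding the two estimates proves (10). ∎

**Proof of Lemma 3.6:** Sum Lemma 3.9 over all blocks, of which there are at most $n$. Within each color, the left-hand sides telescope to at most $U_0$. Since all charges are non-negative,
$$3U_0\ge\frac R6-2\sum_i\ell_i-2n^2\delta.$$
Multiplying by six and using $12n^2\delta=G/50$ gives the lemma. ∎

Theorem 1.1 follows.

**Remark:** Our proof uses the fact that a job's reward does not depend on its size. With correlated rewards, a job may pay only when it consumes nearly all the remaining time, so the reduction to early jobs in Section 3.1 no longer applies. We do not know whether that version admits a constant-factor approximation.

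## A Evaluating Batch Policies

Here we prove Lemma 3.4. Let $\eta=1/(2400n^4)$, and let $p$ be the least integer with $2^{1-p}\le\eta$. To *round* a non-negative integer means to increase it to the nearest integer whose binary digits after the first $p$ are all zero. Rounding multiplies a number by at most $1+\eta$.

In the *rounded model*, the delay is rounded at the start and after every job, and soft rewards are computed from the rounded delays. Let $\widehat U$ be the optimal value of a batch policy in this model.

Once the delay exceeds $B$, all further soft rewards are zero. So only $O(2^p\log(B+2))$ rounded delays matter. The frontier matters only through the set of jobs above it, which takes at most $n+1$ values. Backward induction therefore computes $\widehat U$ and an optimal policy in polynomial time. It uses the states (vertex, rounded delay, frontier) between batches, and (batch, position, rounded delay) within them. No job is repeated, so all values have a common denominator of polynomial bit length.

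Now view a batch policy as a rule mapping the observed sizes to the next batch. The same rule can be run in either model. For the same sizes, the exact delay $Y$ and the rounded delay $\widehat Y$ always satisfy $Y\le\widehat Y\le\gamma Y$, where
$$\gamma=(1+\eta)^{n+1}\le1+4n\eta.$$
Also,
$$0\le(1-Y/b_u)^+-(1-\gamma Y/b_u)^+\le\gamma-1.$$
The good jobs have total reward at most $nG$. So rounding never increases the value of a rule, and decreases it by at most $4n^2\eta G=\delta$. Maximizing over rules gives $U-\delta\le\widehat U\le U$.

Finally, run the optimal rule of the rounded model on the real instance. Its true reward is at least its soft reward, whose expectation is at least $\widehat U(\rho,0,-1)$. ∎
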